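# Near Optimal Approximability of Vertex-Connectivity Network Design

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that for every $\varepsilon>0$ and every large enough $k$, Rooted $k$-Connectivity in undirected graphs has no polynomial-time $k^{1-\varepsilon}$-approximation unless $\mathsf{NP}\subseteq\mathsf{BPP}$. The previous hardness factor was $k^{1/5-\varepsilon}$, and Nutov's $O(k\log k)$-approximation shows that the new exponent is optimal. For the general vertex-connectivity survivable network design problem we give an $O(k\log^{10}n)$-approximation, improving the cubic dependence on $k$ in the ratio of Chuzhoy and Khanna. Under a quasi-polynomial assumption our hardness extends to $k=2^{(\log n)^{1-\gamma}}$, so the optimal exponent of $k$ is $1$ for the general problem too.

The hardness proof starts from an idea in the $k$-CSP construction of Minzer and Zheng: run many consistency tests around one shared question. The algorithm rests on a rounding lemma that preserves connectivity under all failures of $k$ vertices or edges.

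## 1 Introduction

Survivable network design asks for the cheapest network that keeps given pairs of vertices connected after a few failures. For edge failures, Jain [Jai01] gave a $2$-approximation. For vertex failures the ratio must grow polynomially with the number of failures [CCK08], and the degree of this polynomial has remained open.

**Definition 1.1.** An instance of VC-SNDP consists of a simple undirected $n$-vertex graph $G=(V,E)$, edge costs $c\ge0$, and requirements $r(s,t)\in\{0,\dots,k\}$. The goal is to find a cheapest $F\subseteq E$ containing $r(s,t)$ internally vertex-disjoint $s$–$t$ paths for every pair $s,t$. *Rooted $k$-Connectivity* is the special case in which each vertex of a terminal set requires $k$ paths to a common root.

The best ratios known in terms of $k$ are the following.

**Theorem 1.2 ([Nut12, CK12]).** *Rooted $k$-Connectivity has an $O(k\log k)$-approximation, and VC-SNDP has a randomized $O(k^3\log n)$-approximation.*

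On the hardness side, Kortsarz, Krauthgamer and Lee [KKL04] proved a factor of $2^{\log^{1-\varepsilon}n}$ for VC-SNDP with large requirements. Chakraborty, Chuzhoy and Khanna [CCK08] obtained $k^{\Omega(1)}$, and Cheriyan, Laekhanukit, Naves and Vetta [CLNV14] did so for the rooted problem. Laekhanukit [Lae14] gave the explicit exponents $1/10$ for the rooted problem and $1/6$ for the general one. After work of Manurangsi [Man19], Minzer and Zheng [MZ24] raised them to $1/5$ and $1/3$. To our knowledge, this left the exponent in $[1/5,1]$ for the rooted problem and in $[1/3,3]$ for VC-SNDP.

We show that both exponents equal $1$.

**Theorem 1.3.** *For all $\varepsilon,\gamma\in(0,1)$ there is $k_0$ such that the following hold, even for costs in $\{0,1\}$.*

1. *Unless $\mathsf{NP}\subseteq\mathsf{BPP}$, for every fixed $k\ge k_0$, no randomized polynomial-time algorithm approximates Rooted $k$-Connectivity within $k^{1-\varepsilon}$.*
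2. *Unless $\mathsf{NP}\subseteq\mathsf{BPTIME}(2^{\mathrm{polylog}\,n})$, the same is true for every efficiently computable $k=k(n)$ with $k_0\le k(n)\le2^{(\log n)^{1-\gamma}}$.*

**Theorem 1.4.** *VC-SNDP has a randomized polynomial-time $O(k\log^{10}n)$-approximation.*

Thus, for $(\log n)^{\omega(1)}\le k\le 2^{(\log n)^{1-\gamma}}$, VC-SNDP can be approximated within $k^{1+o(1)}$ and, under the assumption above, not within $k^{1-\varepsilon}$. For constant $k$ the ratio of [CK12] is still better than ours, and we do not determine whether its dependence on $n$ is necessary.

**Application to Bulk-Robust Network Design.** Both proofs also apply to a failure model of Adjiashvili, Stiller and Zenklusen [ASZ15].

**Definition 1.5.** An instance of *Bulk-SNDP of width $k$* consists of a graph with edge costs and a list of scenarios. A scenario specifies at most $k$ failing edges and some pairs of vertices. The goal is to find a cheapest subgraph that, in each scenario, connects the specified pairs without using the failing edges.

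Chekuri and Jain [CJ23] gave an $O(k^4\log^7n)$-approximation for this problem.

**Theorem 1.6.** *Theorems 1.3 and 1.4 also hold for Bulk-SNDP of width $k$.*

### 1.1 Proof Overview

#### 1.1.1 The PCP

In the reduction, buying an edge corresponds to giving a label to a PCP variable, so a solution assigns a *list* of labels to each variable. The requirement $k$ will be at least the alphabet size $R$. We therefore need soundness against lists of size nearly $R$. Decoding a two-query test directly handles only size about $\sqrt R$, even if its soundness is optimal.

Minzer and Zheng [MZ25] obtain near optimal hardness for $k$-CSP with a test shaped like a star. Many large subspaces are sampled around one small subspace, and all their labels must agree on it. The acceptance probability is then a high moment of the two-query agreement.

We use this test for two reasons. First, the high moment gives soundness against lists of nearly linear size. Second, the test is an OR, over the label of the center, of an AND over the leaves. It is therefore a connectivity condition in a graph with one edge per queried label.

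We can afford logarithmically many leaves. A simple threshold argument then replaces the hypercontractive counting lemma of [MZ25], and the Grassmann analysis enters only through the two-query theorem of [MZ24]. To reach large $k$ we substitute the test into itself, in the spirit of the self-improvement of monotone formulas [ABMP01].

#### 1.1.2 The Graph

As in [Lae14, Man19], we sample constraints so that each one meets only $D\approx R$ others. As in [KKL04, CCK08, CLNV14], each constraint gets a terminal with $k-1$ free paths, which occupy all exits from its gadget.

If each of $R$ labels were wired directly to $D$ constraints, there would be $RD$ exits. We wire each label through a binary tree. A terminal then blocks only the siblings along its own branch, and the number of exits falls to about $R\log D+D$.

#### 1.1.3 Our Main Rounding Statement

The algorithm follows from the next lemma. Write $c(x)=\sum_e c(e)x_e$.

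**Lemma 1.7.** *Given $G$, $c$, a vector $x\in[0,1]^E$ and $1\le k\le|V|+|E|$, a randomized polynomial-time algorithm finds, with probability at least $1/2$, a set $F\subseteq E$ with the following properties.*

- *$c(F)\le O(k\log^{10}n)\cdot c(x)$.*
- *Let $\Gamma\subseteq V\cup E$ have size at most $k$, and let $s,t\in V\setminus\Gamma$. If the edge capacities $x$ support a unit $s$–$t$ flow in $G-\Gamma$, then $s$ and $t$ are connected in $(V,F)-\Gamma$.*

We recursively split the graph along well-linked separators [CKS05] and buy an expander on each separator. Similar hierarchies are used in data structures for vertex failures [LS22, LPS25]. After $k$ failures, the relevant separator vertices fall into only $O(k\log^2n)$ connected classes. We can therefore take a union bound over all cuts between classes, and cover these cuts by oblivious group Steiner rounding [GKR00, CGL15, CLLZ22].

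## 2 Preliminaries

Logarithms are in base $2$.

### 2.1 Networks and Network Tests

A *network* over a set of labels is an undirected multigraph with a source and a different sink, whose edges carry distinct labels. No node other than the source and sink is isolated. A set $Y$ of labels *satisfies* the network if the edges labeled by $Y$ contain a source–sink path. Joining networks in series computes their AND, and joining them in parallel computes their OR.

**Definition 2.1.** A *$d$-query network test* has a question set $Q$, a distribution $\nu$ on $Q$, and an alphabet $\Sigma$. It jointly samples questions $u_1,\dots,u_d$, each with marginal $\nu$, and a network $\mathcal N$ over $[d]\times\Sigma$.

A *list proof* $\Lambda$ assigns to each $u\in Q$ a distribution $\Lambda(u)$ on subsets of $\Sigma$. The test draws $Y_i\sim\Lambda(u_i)$ independently, even if questions repeat. It accepts if $\{(i,a):a\in Y_i\}$ satisfies $\mathcal N$. The size of the proof is
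$$\|\Lambda\|=\mathbb E_{u\sim\nu}\,\mathbb E_{Y\sim\Lambda(u)}|Y|.$$
An *ordinary proof* assigns a fixed singleton to each question.

**Definition 2.2.** A test has *error at most $\eta$* if it accepts some ordinary proof with probability at least $1-\eta$. It is *$\sigma$-sound* if it accepts every list proof $\Lambda$ with probability at most $\sigma\|\Lambda\|$.

We write $\mathrm{OR}_j(\mathcal T)$ for $j$ independent runs of $\mathcal T$ joined in parallel. This operation changes the parameters $(d,\eta,\sigma)$ to $(jd,\eta^j,j\sigma)$.

### 2.2 Flows, Cuts and Trees

The algorithm uses two standard theorems. The first is the approximate max-flow min-cut theorem for product demands and node capacities.

**Theorem 2.3 ([LR99, FHL08]).** *Given a connected graph with at most $N$ nodes, where $N\ge2$, positive node weights $w$, and a nonempty node set $Z$, one can find one of the following in polynomial time.*

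- *A distribution $P(a,b)$ on $a$–$b$ paths for all $a,b\in Z$, such that every node $u$ satisfies*
$$\sum_{a,b\in Z}\frac{w(a)w(b)}{w(Z)}\Pr[u\in P(a,b)]\le O(\log N)\,w(u).\tag{1}$$
- *A partition $(A,S,B)$ of the nodes, with no edge between $A$ and $B$, such that $w(S)<\min\{w(Z\setminus A),w(Z\setminus B)\}$.*

The second is the embedding of a metric into trees.

**Theorem 2.4 ([FRT04]).** *Consider a metric on at most $3N$ points with nonzero distances in $[1,N^5]$. In polynomial time one can sample nested partitions $\mathcal P_0,\dots,\mathcal P_h$, with $h=O(\log N)$, such that:*

- *$\mathcal P_0$ consists of singletons, $\mathcal P_h$ has one part, and the parts of $\mathcal P_i$ have diameter less than $2^i$;*
- *for all points $a,b$, we have $\mathbb E\sum_{i:\,\mathcal P_i\text{ separates }a,b}2^i\le O(\log N)\,\mathrm{dist}(a,b)$.*

## 3 The PCP Construction

### 3.1 Hardness of Projection Games

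A projection game $\Psi$ consists of an explicitly given distribution on pairs of questions $(u,v)$ and maps $\pi_{uv}:\Sigma_A\to\Sigma_B$. Its value $\mathrm{val}(\Psi)$ is the maximum of $\Pr[\pi_{uv}(A(u))=B(v)]$ over labelings $A,B$. We use the following theorem as a black box.

**Theorem 3.1 ([MZ24]).** *For every $\xi>0$ there are arbitrarily large $q$ such that, for every $\delta>0$, it is NP-hard to distinguish the following cases for a projection game with alphabets of size at most $q$:*

- *YES case: $\mathrm{val}(\Psi)\ge1-\delta$.*
- *NO case: $\mathrm{val}(\Psi)\le q^{-(1-\xi)}$.*

Fix $0<\xi<1/7$. Put $\theta=q^{-(1-\xi)}$ and $\ell=\lceil\log(1/\theta)\rceil+1$. Choose $q$ large enough that
$$400\,\ell^2\lceil\log q\rceil\le q^{\xi},\tag{2}$$
and set $\delta=1/(4\ell^2)$. Let $\Psi$ be a game of size $m$ with these parameters.

### 3.2 The Star Test

The questions of the test are the left questions of $\Psi$, and its alphabet is $\Sigma_A$. A *star* is generated as follows.

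1. Sample $v$, and then sample $u_1,\dots,u_\ell$ independently conditioned on $v$.
2. For each $b\in\Sigma_B$, create a chain of $\ell$ stages from the source to the sink. Stage $i$ consists of parallel edges labeled $(i,a)$, one for each $a\in\pi_{u_iv}^{-1}(b)$. Different chains share only the source and the sink.

Each label occurs once, because $\pi_{u_iv}$ is a function. The star accepts exactly when $\bigcap_i\pi_{u_iv}(Y_i)\neq\emptyset$.

Let $\mathcal T_1$ consist of $\ell$ independent stars joined in series. It makes $\ell^2$ queries.

### 3.3 The Composed PCP

The product $\mathcal T\otimes\mathcal T'$ of two tests has question distribution $\nu\times\nu'$ and alphabet $\Sigma\times\Sigma'$. It runs the two samplers independently, obtaining $((u_i),\mathcal N)$ and $((u'_j),\mathcal N')$, and queries all pairs $(u_i,u'_j)$. Its network is obtained by replacing each edge $(i,a)$ of $\mathcal N$ with a copy of $\mathcal N'$. In that copy, the label $(j,a')$ is renamed $((i,j),(a,a'))$.

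Define $\mathcal T_{j+1}=\mathrm{OR}_2(\mathcal T_1\otimes\mathcal T_j)$. For an integer $\tau\ge1$, set
$$R=q^\tau,\qquad \mathcal T^\star=\mathrm{OR}_{2\tau\lceil\log q\rceil}(\mathcal T_\tau).$$

The alphabet of $\mathcal T^\star$ has size at most $R$, and there are at most $m^\tau$ questions. Since $2\tau\lceil\log q\rceil\le(2\lceil\log q\rceil)^\tau$, inequality (2) bounds the number of queries by
$$d\le(4\ell^2\lceil\log q\rceil)^\tau\le R^\xi.$$
The test can be sampled in time $\mathrm{poly}(m,R)$.

## 4 Analysis of the PCP

**Lemma 4.1.** *In the YES case $\mathcal T^\star$ has error at most $R^{-4}$. In the NO case it is $R^{-(1-2\xi)}$-sound.*

### 4.1 Completeness

A labeling of value $1-\delta$ shows that $\mathcal T_1$ has error at most $\ell^2\delta=1/4$. Given ordinary proofs $A,A'$ for two tests, their product accepts the proof $(u,u')\mapsto(A(u),A'(u'))$ whenever both runs accept. Hence errors at most add under products.

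By induction, $\mathcal T_{j+1}$ has error at most $(1/4+1/4)^2=1/4$. So $\mathcal T^\star$ has error at most $4^{-2\tau\lceil\log q\rceil}\le R^{-4}$.

### 4.2 Soundness

**Lemma 4.2.** *If $\mathrm{val}(\Psi)\le\theta$, then $\mathcal T_1$ is $100\theta$-sound.*

*Proof.* Fix a list proof of size $L$, and let $\alpha$ be the probability that one star accepts it. Acceptance requires $Y_1\ne\emptyset$, so $\alpha\le L$.

Let $p_v(b)=\Pr[b\in\pi_{uv}(Y)\mid v]$, where $Y\sim\Lambda(u)$. Then $\mathbb E_v\sum_bp_v(b)\le L$. Call $v$ *heavy* if $p_v(b)>1/2$ for some $b$, and let $\beta$ be the probability that $v$ is heavy. The leaves are independent given $v$, so
$$\alpha\le\beta+\mathbb E_v\Big[\mathbf 1_{v\text{ not heavy}}\sum_bp_v(b)^\ell\Big]\le\beta+2^{-(\ell-1)}L\le\beta+\theta L.$$

To bound $\beta$, label each heavy $v$ by some $B(v)$ with $p_v(B(v))>1/2$. Label $u$ by a uniform element of a set $Y\sim\Lambda(u)$, and choose all undefined labels arbitrarily. We have $B(v)\in\pi_{uv}(Y)$ with probability at least $\beta/2$. By Markov's inequality, $|Y|>1/(16\theta)$ with probability at most $16\theta L$. Therefore
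$$\theta\ge\mathrm{val}(\Psi)\ge16\theta\,(\beta/2-16\theta L).$$
This gives $\beta\le1/8+32\theta L$, and so $\alpha\le1/8+33\theta L$.

If $\theta L\ge1/100$, the lemma is trivial. Otherwise $\alpha\le1/2$, and $\mathcal T_1$ accepts with probability $\alpha^\ell\le 2^{-(\ell-1)}L\le\theta L$. ∎

**Lemma 4.3.** *If $\mathcal T$ is $\sigma$-sound and $\mathcal T'$ is $\sigma'$-sound, then $\mathcal T\otimes\mathcal T'$ is $\sigma\sigma'$-sound.*

*Proof.* Let $\Lambda$ be a list proof for the product. For each $(u,a)$ define a list proof $\Lambda_{u,a}$ for $\mathcal T'$. On question $u'$, it draws $Y\sim\Lambda(u,u')$ and returns $\{a':(a,a')\in Y\}$. Then $\mathbb E_u\sum_a\|\Lambda_{u,a}\|=\|\Lambda\|$.

For each outcome $\omega=((u'_j),\mathcal N')$ of the second sampler, define a list proof $\Lambda^\omega$ for $\mathcal T$. On question $u$, it draws $Y_j\sim\Lambda(u,u'_j)$ independently. It returns the set of all $a$ for which $\{(j,a'):(a,a')\in Y_j\}$ satisfies $\mathcal N'$.

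The lists for different queries are drawn independently. So, conditioned on $\omega$, the product accepts $\Lambda$ with exactly the probability that $\mathcal T$ accepts $\Lambda^\omega$. Its acceptance probability is thus at most
$$\sigma\,\mathbb E_\omega\|\Lambda^\omega\|=\sigma\,\mathbb E_u\sum_a\Pr[\mathcal T'\text{ accepts }\Lambda_{u,a}]\le\sigma\sigma'\|\Lambda\|.\qquad∎$$

By these two lemmas, $\mathcal T_\tau$ is $(200\theta)^\tau$-sound in the NO case. Hence $\mathcal T^\star$ is $(400\lceil\log q\rceil\theta)^\tau$-sound, and (2) completes the proof of Lemma 4.1.

## 5 Proof of Theorem 1.3

We first turn the test into a sparse system of constraints, and then encode the system in a graph.

### 5.1 Gaining Bounded Degree

**Definition 5.1.** A *$(d,R,D)$-system* consists of a set $\mathcal B$ of blocks, an alphabet $\Sigma$ of size at most $R$, and a list of constraints. Each constraint $C$ has a set $\mathcal B_C$ of $d$ blocks and a network $\mathcal N_C$ over $\mathcal B_C\times\Sigma$ that the full label set satisfies. Each constraint shares blocks with fewer than $D$ others. The *optimum* is the least size of a set $Y\subseteq\mathcal B\times\Sigma$ satisfying all the networks.

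**Lemma 5.2.** *Let $R=q^\tau$ be large enough, and let $D$ be the least power of two with $D\ge R^{1+3\xi}$. A randomized algorithm running in time $m^{O(\tau)}$ either rejects $\Psi$ or outputs a $(d,R,D)$-system and an integer $M$. With probability at least $0.9$:*

- *in the YES case, it outputs a system with optimum at most $3M$;*
- *in the NO case, it rejects or outputs a system with optimum greater than $MR^{1-2\xi}/4$.*

*Proof.* Let $Q,\nu,\Sigma$ be those of $\mathcal T^\star$, and put $M=R|Q|$. Create $\lceil M\nu(u)\rceil$ blocks for each question $u$. There are at most $2M$ blocks in all.

Sample $T=32MR$ independent constraints. To sample one, run $\mathcal T^\star$ and send each query independently to a uniform block of its question. A given query lands in a given block with probability at most $1/M$.

Discard every constraint that

- uses a block twice,
- shares blocks with at least $D$ other sampled constraints, or
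- is not satisfied by the full label set.

Reject if more than $T/2$ constraints are discarded.

*Completeness.* The three events above have probabilities at most $d^2/M$, $Td^2/(MD)\le32R^{-\xi}$ and $R^{-4}$, respectively. By Markov's inequality, the probability of rejection tends to $0$ as $R$ grows.

Give each block the label of its question in the ordinary proof from Lemma 4.1. This uses at most $2M$ pairs. Repair each violated remaining constraint by adding all of its at most $dR\le R^2$ labels. The expected number of added pairs is at most $TR^{-4}R^2=32M/R$. So it is at most $M$ except with probability $32/R$.

*Soundness.* Fix $Y$ with $|Y|\le MR^{1-2\xi}/4$. It defines a list proof that answers $u$ with the list of a uniform block of $u$. This proof has size at most $|Y|/M$. By Lemma 4.1, $Y$ satisfies each sampled constraint with probability at most $1/4$.

By Hoeffding's inequality, $Y$ satisfies at least $T/2$ of them with probability at most $e^{-T/8}=e^{-4MR}$. There are at most $2^{2MR}$ sets $Y$. So with probability at least $0.9$, no set of this size satisfies $T/2$ sampled constraints. ∎

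### 5.2 Gaining a Small Boundary

**Lemma 5.3.** *Given a $(d,R,D)$-system with $D=2^h$ and an integer $k\ge4dR(h+1)+D+3$, one can construct an instance of Rooted $k$-Connectivity with costs in $\{0,1\}$ and the same optimum. The running time is polynomial in $k$ and the size of the system.*

*Proof.* Each block $u$ lies in at most $D$ constraints. Give these constraints distinct addresses $z(C,u)\in\{0,1\}^h$. All edges below have cost $0$ unless stated otherwise.

*The gadget graph.* For each $(u,a)\in\mathcal B\times\Sigma$, create two complete binary trees of depth $h$. Their vertices are $(u,a,j,z)$, where $j\in\{0,1\}$ and $z$ is a binary string of length at most $h$. Join the two tree roots by an edge of cost $1$. We identify a set of such edges with a subset $Y\subseteq\mathcal B\times\Sigma$.

For each constraint $C$, create a private copy of the nodes of $\mathcal N_C$. If an edge of $\mathcal N_C$ has label $(u,a)$ and ends $p_0,p_1$, join $p_j$ to the leaf $(u,a,j,z(C,u))$ for $j=0,1$.

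We associate two sets with $C$.

- $I_C$ consists of the private nodes of $C$ and all vertices $(u,a,j,z)$ such that $u\in\mathcal B_C$ and $z$ is a prefix of $z(C,u)$.
- $S_C$ consists of the siblings of the non-root tree vertices in $I_C$.

Addresses are distinct, so the neighbors of $I_C$ outside $I_C$ in the gadget graph are exactly the vertices of $S_C$. The graph induced on $I_C$ is a subdivision of $\mathcal N_C$, together with separate paths for unused labels. Consequently,

> $(\ast)$ the free edges and $Y$ connect the source and sink of $C$ inside $I_C$ if and only if $Y$ satisfies $\mathcal N_C$.

*The terminals.* Add a root $\rho$ and a terminal $t_C$ for each constraint. For every gadget vertex or terminal $y$, add a relay $y^*$ adjacent to $y$ and to $\rho$. Let $O_C$ be the set of terminals of the other constraints that share a block with $C$.

Join the sink of $C$ to $\rho$. Join $t_C$ to the source of $C$ and to every vertex of
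$$\Gamma_C=S_C\cup O_C\cup\{y^*:y\in I_C\cup\{t_C\}\}.$$

We have $|S_C|\le2dRh$, $|O_C|\le D-1$ and $|I_C|\le2dR(h+1)+2dR+2$. Hence $|\Gamma_C|\le k-1$. Enlarge $\Gamma_C$ to size exactly $k-1$ with new padding vertices, adjacent only to $t_C$ and $\rho$.

*Completeness.* Suppose $Y$ satisfies the system. The following $k-1$ free paths are internally disjoint and avoid $I_C$:

- $t_C,y,y^*,\rho$ for $y\in S_C\cup O_C$;
- $t_C,y^*,\rho$ for $y\in I_C\cup\{t_C\}$;
- one path through each padding vertex of $C$.

By $(\ast)$ there is a further path whose internal vertices lie in $I_C$.

*Soundness.* Suppose the free edges and $Y$ are feasible. Then some $t_C$–$\rho$ path avoids $\Gamma_C$.

Sharing a block is a symmetric relation, so the only neighbor of $t_C$ outside $\Gamma_C$ is the source of $C$. If another terminal $t_{C'}$ is adjacent to some $y\in I_C$, then $y\in S_{C'}$, and so $t_{C'}\in O_C$. A gadget vertex outside $I_C$ or a relay that is adjacent to $I_C$ also lies in $\Gamma_C$.

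Thus the path enters $I_C$ at the source and can leave only from the sink. By $(\ast)$, $Y$ satisfies $\mathcal N_C$. ∎

### 5.3 Hardness of Rooted $k$-Connectivity

*Proof of Theorem 1.3.* Take $\xi=\varepsilon/7$. Given a large $k$, choose the largest $\tau$ for which $R=q^\tau$ satisfies $R^{1+4\xi}\le k$. Since $d\le R^\xi$ and $D\le2R^{1+3\xi}$, Lemma 5.3 applies to the system from Lemma 5.2. The gap between the two cases is
$$\frac{R^{1-2\xi}}{12}\ge\frac{k^{(1-2\xi)/(1+4\xi)}}{12q}\ge\frac{k^{1-6\xi}}{12q}>k^{1-\varepsilon}.$$
The reduction takes time $m^{O(\log k)}$, which proves the first item.

For the second item, set $n=2^{\lceil(\log m)^{2/\gamma}\rceil}$ and $k=k(n)$. For large $m$, the graph has at most $2^{O((\log n)^{1-\gamma/2})}\le n$ vertices. Add isolated vertices to reach exactly $n$. A $k^{1-\varepsilon}$-approximation then decides the problem of Theorem 3.1 in randomized quasi-polynomial time. ∎

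For the hardness part of Theorem 1.6, use the gadget graph alone. The scenario for $C$ fails the at most $2dRh\le k$ edges between $I_C$ and $S_C$, and asks to connect the source and sink of $C$. By $(\ast)$, the optimum is again that of the system.

## 6 Proof of Theorem 1.4

We first derive the theorem from Lemma 1.7, and then prove the lemma.

*Proof of Theorem 1.4.* Minimize $c(x)$ over $x\in[0,1]^E$, subject to the following condition for each pair $s,t$: there is an $s$–$t$ flow of value $r(s,t)$ with edge capacities $x$ and unit capacities on all other vertices. This is a polynomial-size linear relaxation.

Deleting fewer than $r(s,t)$ edges or vertices other than $s,t$ leaves at least one unit of this flow. So no such deletion separates $s$ from $t$ in the set $F$ given by Lemma 1.7. By Menger's theorem, $F$ is feasible. Feasibility can be checked, so repetition amplifies the success probability. ∎

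For the algorithmic part of Theorem 1.6, use the relaxation that asks, in each scenario, for a unit flow for each pair avoiding the failing edges. Then apply Lemma 1.7.

### 6.1 Tools for the Rounding

Let $N=|V|+|E|$ and $\lambda=\log N=O(\log n)$. We may assume that $N$ exceeds a fixed constant.

**Normalization.** Replace $x_e$ by $\min\{1,\lfloor2Nx_e\rfloor/N\}$ and delete the edges of capacity $0$. This at most doubles $c(x)$, and every set of edges with total capacity at least $1$ keeps that property.

If now $c(x)=0$, output all remaining edges. Otherwise add $c(x)/N$ to every cost, which at most doubles $c(x)$ again. Each remaining edge had cost at most $Nc(x)$, so after rescaling all costs lie in $[1,2N^2]$.

**The incidence graph.** Let $\widehat G$ have *node* set $V\cup E$, with a *link* between each edge and each of its endpoints. Vertices have cost $0$. For an integer $K$ chosen below, define
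$$w(v)=1\quad(v\in V),\qquad w(e)=\min\{1,Kx_e\}\quad(e\in E).$$
Nodes of weight $1$ are *full*, and the others are *thin*. All weights are positive multiples of $1/N$. The constants in this subsection do not depend on $K$.

**Lemma 6.1.** *For every connected node set $C$ of $\widehat G$, one can efficiently find a nonempty $Z\subseteq C$ and path distributions inside $C$ satisfying (1), such that each component of $C\setminus Z$ has at most $|C|/2$ nodes.*

*Proof.* Start with $Z=C$ and apply Theorem 2.3. If it returns a partition, name the sides so that $|A|\le|B|$, and replace $Z$ by $(Z\cap B)\cup S$.

Each new component lies in $A$ or in an old component, so the size condition is preserved. In particular, $Z$ remains nonempty. Its weight changes by $w(S)-w(Z\setminus B)\le-1/N$. After at most $N^2$ replacements, the theorem returns path distributions. ∎

Apply Lemma 6.1 to each component of $\widehat G$, and recursively to the components it leaves. Call the sets $C$ that arise *clusters*, and denote their separators by $Z_C$. The separators partition the nodes, and every node lies in at most $\lambda+1$ clusters.

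**Lemma 6.2.** *There is an absolute constant $c_0$ such that, for each cluster $C$, one can sample a node set $H_C\subseteq C$, called the core, and for each $a\in Z_C$ a path $Q_a\subseteq C$ starting at $a$, called its tail, with the following properties.*

1. *$\mathbb E\big[c(H_C)+\sum_{a\in Z_C}w(a)c(Q_a)\big]\le O(\lambda)\sum_{u\in C}w(u)c(u)$.*
2. *With probability at least $1-N^{-2}$, for every node set $\Gamma$ there is a set $L_C$ with $Z_C\cap\Gamma\subseteq L_C\subseteq Z_C$ and $w(L_C)\le c_0\lambda|\Gamma\cap C|$, such that any $a,a'\in Z_C\setminus L_C$ are connected in $(H_C\cup Q_a\cup Q_{a'})\setminus\Gamma$.*

*Proof.* Let $W=w(Z_C)$. Greedily divide $Z_C$ into bins of weight less than $2$, all but the last having weight at least $1$. If there is more than one bin, there are at most $2W$ of them.

Place a bounded-degree expander multigraph on the bins, such that every set $J$ of at most half the bins has at least $|J|$ outgoing edges. If there is only one bin, use no edges.

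Each bin $i$ independently chooses a meeting point $b_i\in Z_C$, with probabilities proportional to $w$. For each $a$ in bin $i$, sample $Q_a\sim P(a,b_i)$. For each expander edge $ij$, sample a *core path* from $P(b_i,b_j)$. All paths are independent given the meeting points. Let $H_C$ be the union of the core paths.

Fix a node $u$. By (1), both the number of core paths through $u$ and the load $\sum_aw(a)\mathbf 1[u\in Q_a]$ have expectation $O(\lambda)w(u)$. This proves the first item.

Different bins contribute independently to the load, and each contributes at most $2$. The expander is a union of $O(1)$ matchings, and the core paths of one matching are independent. By Chernoff's bound, with probability at least $1-N^{-2}$ both quantities are $O(\lambda)$ for every $u$.

In that event, $\Gamma$ meets $j=O(\lambda|\Gamma\cap C|)$ core paths. Delete the corresponding expander edges. We claim that some component contains all but at most $2j$ bins. If a component has more than half the bins, its complement has at most $j$ bins by expansion. Otherwise, summing the expansion inequality over the components shows that there are at most $2j$ bins in all.

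Let $L_C$ consist of the nodes in bins outside this component and the nodes whose tails meet $\Gamma$. Its weight is $O(\lambda|\Gamma\cap C|)$. Any two other nodes of $Z_C$ are joined by their tails and the surviving core paths. ∎

The last tool is a version of the oblivious rounding of [CGL15, CLLZ22], which builds on [GKR00]. We prove it in the form we need.

**Lemma 6.3.** *Let $J$ be a connected graph with at most $3N$ nodes, link prices $p\in[1,2N^3]$, and link capacities $x$ that are multiples of $1/N$. One can sample a set of links with expected price $O(\lambda^3)\sum_gp(g)x(g)$ and the following property. If disjoint node sets $A,B$ are joined by a flow of value $f\le1$, then the sample contains an $A$–$B$ path with probability $\Omega(f/\lambda^2)$.*

*Proof.* Apply Theorem 2.4 to the shortest-path metric of $p$. The partitions form a rooted tree of depth $h=O(\lambda)$ whose leaves are the nodes of $J$. Choose a representative in each part. Map each tree edge to a shortest path between the representatives of its ends. Give the tree edge $g$ above a part the capacity $z(g)$ of all links leaving that part.

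The path for a tree edge above level $i$ has price less than $2^{i+1}$. Hence the sum of $z(g)$ times the price of the path of $g$ has expectation $O(\lambda)\sum px$. Moreover, every flow in $J$ induces a feasible flow in the tree.

For a tree node $y$ and $j\in\{0,\dots,\lceil\lambda\rceil\}$, define a *trial* as follows. For an edge $g$ below $y$, let $\beta_g$ be the minimum of $1$ and all values $2^jz(g')$ on the path from $y$ through $g$. Working downwards, keep an edge $g$ at $y$ with probability $\beta_g$. Keep a child $g$ of a kept edge $g'$ with probability $\beta_g/\beta_{g'}$. Thus $g$ is kept with probability $\beta_g\le2^jz(g)$.

Independently for each $(y,j)$, with probability $2^{-j}$ run two independent trials. Output the paths of all kept edges. Each tree edge $g$ is kept with probability $O(\lambda^2)z(g)$, which gives the price bound.

Suppose the capacities $2^jz$ support a unit downward flow $\varphi$ from $y$ to $A$. Then $\varphi_g\le\beta_g$ for every $g$. Identify each leaf with the edge above it, and in one trial let
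$$X=\sum_{a\in A:\,\varphi_a>0}\frac{\varphi_a}{\beta_a}\,\mathbf 1[a\text{ is reached}].$$
We have $\mathbb EX=1$. Two leaves whose paths from $y$ last share the edge $g$ are both reached with probability $\beta_a\beta_{a'}/\beta_g$. Therefore
$$\mathbb EX^2\le1+\sum_g\varphi_g^2/\beta_g\le1+\sum_g\varphi_g\le1+h.$$
So the trial reaches $A$ with probability at least $1/(h+1)$. The same holds for $B$.

By flow integrality, the tree has an $A$–$B$ flow of value between $f$ and $1$ whose path values are multiples of $1/N$. Let $f_y$ be the total value of the paths with highest node $y$. If $f_y>0$, choose $j$ with $f_y/2<2^{-j}\le f_y$. The trials for $(y,j)$ connect $A$ to $B$ with probability at least $f_y/(2(h+1)^2)$. These events are independent for different $y$, so one of them occurs with probability $\Omega(f/\lambda^2)$. ∎

### 6.2 Proof of Lemma 1.7

Set $K=\lceil2c_0k\lambda(\lambda+1)\rceil$, and sample all cores and tails.

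We define a collection of graphs called *pieces*. The piece of a cluster $C$ is $\widehat G[C]$ together with all links leaving $C$. Each leaving link ends in its own copy of the outside node, called a *port*. In addition, every single link is a piece, and both of its ends are ports. Each piece has at most $3N$ nodes, and each link lies in $O(\lambda)$ pieces.

A link incident to $e\in E$ has capacity $x_e$. Its price is $p(e)=c(Q_e)$ if $e$ is thin, and $p(e)=c(e)$ otherwise. The algorithm is as follows, where $c_1$ is a large constant.

1. On every piece, run Lemma 6.3 independently $T=\lceil c_1k\lambda^4\rceil$ times.
2. Call a node *active* if it is full or is an end of a sampled link.
3. Let $F$ consist of all edges that lie in a core or in the tail of an active node.

A tail contains its first node, so every active edge belongs to $F$.

#### 6.2.1 The Cost

We have $\sum_uw(u)c(u)\le Kc(x)$. Summing Lemma 6.2 over the clusters gives
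$$\mathbb E\Big[\sum_Cc(H_C)+\sum_aw(a)c(Q_a)\Big]\le O(\lambda^2)Kc(x).\tag{3}$$
This bounds the expected cost of the cores and the tails of full nodes by $O(k\lambda^4)c(x)$.

A thin edge has $x_e=w(e)/K$, so (3) also gives $\mathbb E\sum_ep(e)x_e=O(\lambda^2)c(x)$. The tails of thin active nodes cost at most the total price of the sampled links. Their expected cost is therefore at most
$$T\cdot O(\lambda^3)\cdot O(\lambda)\cdot O(\lambda^2)\,c(x)=O(k\lambda^{10})\,c(x).$$
By Markov's inequality, the required cost bound holds with probability at least $0.9$.

#### 6.2.2 The Classes

There are at most $N$ clusters, so the second item of Lemma 6.2 holds for all of them with probability at least $1-1/N$. Fix such cores and tails, and fix $\Gamma,s,t$ as in Lemma 1.7.

Call a cluster *open* if it meets $\Gamma\cup\{s,t\}$. There are at most $(k+2)(\lambda+1)$ open clusters. Let $X$ be the union of their separators, so that $\Gamma\cup\{s,t\}\subseteq X$. The parent of an open cluster is open. Hence every component of $\widehat G-X$ is a cluster that is not open.

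Call a node *lost* if it lies in $L_C$ for some open $C$. The lost nodes have total weight at most $c_0\lambda k(\lambda+1)\le K/2$. So the thin lost edges have total $x$-capacity at most $1/2$. We may thus fix an $s$–$t$ flow of value $1/2$ that avoids both these edges and $\Gamma$.

The *classes* are the following disjoint sets:

- the set $Z_C\setminus L_C$, for each open cluster $C$;
- a singleton for each full lost node outside $\Gamma$.

There are $O(k\lambda^2)$ classes, and they avoid $\Gamma$. Every node of $X$ used by the flow belongs to a class, and this includes $s$ and $t$. The classes do not depend on Step 1. By Lemma 6.2, any two active nodes in one class are connected in $\widehat G[V\cup F]-\Gamma$.

#### 6.2.3 The Success Probability

Fix a red–blue coloring of the classes in which $s$ is red and $t$ is blue. On every flow path there is a red node for which the next node of the path in $X$ is blue. The segment between them is a single link, or has its interior in one component of $\widehat G-X$. In either case it runs from a red port to a blue port of a piece.

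These segments give flows of values $f_J$ in their pieces $J$, with $\sum_Jf_J=1/2$. By Lemma 6.3 and independence, Step 1 joins a red port to a blue port in one of these pieces, except with probability
$$\exp\Big(-\Omega\Big(T\sum_Jf_J/\lambda^2\Big)\Big)=\exp\big(-\Omega(c_1k\lambda^2)\big).$$
Ports have degree one, so the interior of the resulting path is empty or lies in a cluster that is not open. The path therefore avoids $\Gamma$, and all its nodes are active.

There are at most $(N+1)^{k+2}\,2^{O(k\lambda^2)}$ choices of $\Gamma,s,t$ and the coloring. For large enough $c_1$, with probability at least $0.9$ such a path exists for every choice.

Assume this event occurs, and suppose that $s$ and $t$ are disconnected in $(V,F)-\Gamma$. Color a class red if it has an active node connected to $s$ in $\widehat G[V\cup F]-\Gamma$, and blue otherwise. Then every active red node is connected to $s$. Since $s$ and $t$ are active, $s$ is red and $t$ is blue. The path found above connects an active blue node to an active red node, and hence to $s$. This contradicts the definition of the coloring.

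The total failure probability is at most $0.1+1/N+0.1<1/2$, which proves Lemma 1.7. ∎
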